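\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[a4paper,margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathcal N}
\newcommand{\vr}{\varrho}
\newcommand{\one}{\mathbf 1}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title[Blow-up along analytic links for the Keller--Segel system]{Finite-time blow-up along analytic knots and links for the three dimensional Keller--Segel system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We remove axial symmetry from the construction of ring singularities for the Keller--Segel system. Every real-analytic link in $\R^3$ is the blow-up set of a positive classical solution in a tubular neighbourhood, with bounded boundary values, the planar profile and the sharp planar rate. For coaxial rings we solve the Cauchy problem in every dimension $n\ge3$. In the opposite direction, a generic smooth curve is not the blow-up set of any solution of the Cauchy problem with this rate and exponentially decaying data.
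\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the Keller--Segel system \cite{KS}
\begin{equation}\label{KS}
\partial_tu=\Delta u-\nabla\cdot(u\nabla v),\qquad -\Delta v=u\qquad\text{in }\Omega\times(-T,0),\quad\Omega\subset\R^n,
\end{equation}
a model for chemotaxis and for self-gravitating Brownian particles. We speak of the \emph{Cauchy problem} when $\Omega=\R^n$ and $v$ is the Newtonian potential of $u$. The blow-up time is always $t=0$, and $\theta=-t$ is the time that remains. The \emph{blow-up set} consists of the points near which $u$ is unbounded. Blow-up is of type I if $\theta\|u(t)\|_\infty$ is bounded, and of type II if not.

In the plane, the stable singularity is a steady state that shrinks at a type II rate:
\[
U(r)=\frac8{(1+r^2)^2},\qquad \lambda(t)=2e^{-\frac{\gamma+2}2}\sqrt\theta\,e^{-\sqrt{|\ln\theta|/2}},
\]
where $\gamma$ is Euler's constant. It was found by Herrero and Vel\'azquez \cite{HV}. Collot, Ghoul, Masmoudi and Nguyen \cite{CGMN1} obtained the sharp rate and nonradial stability, and Mizoguchi \cite{Mi} showed that it describes all radial blow-up. Solutions with several blow-up points are built in \cite{BDdPM1}.

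In $\R^3$ there are, among others, collapsing spheres \cite{CGMN2} and nonradial type I point singularities \cite{CNNZ}. Hou, Nguyen and Song \cite{HNS} lifted the planar singularity to a round ring. Buseghin, D\'avila, del Pino and Musso \cite{BDdPM2}, in the work closest to ours, prescribed any finite family of coaxial rings and obtained the sharp rate. Both constructions need axial symmetry, and the ring is expected to be unstable without it \cite{HNS}; see also \cite{BB}.

\underline{Blow-up without symmetry:} Let $\Gamma\subset\Omega$ be a compact submanifold of codimension two, and let $d$ be the distance to $\Gamma$. Let $u_0(r,t)$ be the radial planar blow-up solution of Section \ref{first}. We say that a solution \emph{collapses on $\Gamma$} if:
\begin{itemize}
\item[(i)] $u$, $v$ and all their space derivatives are bounded on $\{x\in\Omega:d\ge d_0\}\times(-T,0)$, for each $d_0>0$;
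\item[(ii)] $u(x,t)=\lambda(t)^{-2}\big(U(d/\lambda(t))+o(1)\big)$ as $t\to0$, uniformly in $\Omega$;
\item[(iii)] $u(x,t)=u_0(d,t)\big(1+O((d^2+\theta)^c)\big)$ near $\Gamma$, for some $c>0$.
\end{itemize}
The blow-up set is then exactly $\Gamma$. Our main theorem allows every knot and link type.

\begin{theorem}\label{main}
Let $\Gamma\subset\R^3$ be any finite union of disjoint embedded real-analytic closed curves. For every small $\delta>0$, system \eqref{KS} has a positive classical solution in $\{d<\delta\}\times(-\delta^2,0)$ that collapses on $\Gamma$.
\end{theorem}

The initial and boundary values are produced by the construction, as in \cite{DdPPW} for the harmonic map flow. By (i), the boundary values stay bounded up to the blow-up time. For round rings no boundary is needed, and we extend the theorem of \cite{BDdPM2} to all dimensions.

\begin{theorem}\label{rings}
Let $n\ge3$, let $(r_j,z_j)$ be finitely many distinct points of $(0,\infty)\times\R$, and let $\Gamma=\bigcup_j\{(x',x_n):|x'|=r_j,\ x_n=z_j\}$. The Cauchy problem in $\R^n$ has a positive solution, with exponentially decaying datum, that collapses on $\Gamma$.
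\end{theorem}

One might hope that the Cauchy problem admits every smooth closed curve. This is false, even if no profile is prescribed.

\begin{theorem}\label{generic}
There is a residual set of $C^\infty$ embeddings $S^1\to\R^3$ with the following property. No arc of the curve lies in the blow-up set of a nonnegative classical solution of the Cauchy problem that satisfies, for some $a>0$, $p\in(0,1)$ and $C$,
\begin{equation}\label{class}
\int_{\R^3}e^{a|x|}u(x,-T)\,dx<\infty,\qquad \|u(t)\|_\infty\le C\theta^{-1}e^{|\ln\theta|^p}.
\end{equation}
\end{theorem}

Property (ii) implies the second bound for any $p>1/2$. We do not decide whether noncircular analytic curves occur for the Cauchy problem, nor whether analyticity is necessary for solutions in a tube.

The proof of Theorem \ref{main} departs from \cite{BDdPM2} in three ways.
\begin{itemize}
\item We linearize around an exact planar solution. Weighted energy estimates then give the inner theory, up to four bad directions.
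\item Along a general curve, bad directions occur at infinitely many tangential frequencies $k$. We remove them with the harmonic part of $v$, which acts on the core during a short time window depending on $k$.
\item These harmonic functions grow like $e^{|k|d}$. We therefore use tangentially analytic norms, with a radius that decreases in $d$ and in $t$. The forward heat flow is badly behaved in such norms, so the outer theory rests on a Carleman estimate instead of barriers. The commutator and duality method behind it is classical \cite{Ho,FI}.
\end{itemize}

Section \ref{first} describes the planar solution and Section \ref{innersec} contains the inner theory. Section \ref{gluing} sets up the gluing scheme and Section \ref{outersec} contains the outer theory. Theorems \ref{main} and \ref{rings} are proved in Section \ref{proofsec}, and Theorem \ref{generic} in Section \ref{gensec}.

\section{The first approximation $u_0$}\label{first}
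For $y\in\R^2$ we write $r=|y|$, ${}'=\partial_r$ and $\vr=\sqrt{r^2+\theta}$, and $\vartheta$ is the polar angle. The smooth cut-off $\chi_0\ge0$ equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. The letter $\epsilon$ denotes an arbitrarily small positive number. It may change from line to line, and constants may depend on it.

We use the following theorem of \cite{Mi}, in the form given in \cite[Theorem 1.1(3)]{BC}. \emph{A nonnegative radial solution of the planar Cauchy problem, with finite second moment and mass greater than $8\pi$, blows up in finite time. If that time is $0$, then $\|\lambda^2u(\lambda\,\cdot,t)-U\|_\infty\to0$ as $t\to0$.}

Fix a radially nonincreasing function in $C_c^\infty(\R^2)$ of mass $2\pi$, and multiply it by $4+\iota^2$, where $\iota>0$ is small. Let $(u_0,v_0)$ be the solution with this datum, translated in time to blow up at $t=0$. It is radially nonincreasing and rapidly decaying. Put
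\[
m=\int_0^ru_0\,s\,ds=-rv_0',\qquad a=-\int_0^ru_0'\,s^2ds=2m-r^2u_0,\qquad \nu=\frac{r^2}{\lambda^2+r^2}.
\]

\begin{lemma}\label{planar}
If $\theta_0=\theta_0(\iota)$ is small, then for $r>0$ and $\theta\le\theta_0$, with constants independent of $\iota$,
\begin{equation}\label{close}
\begin{gathered}
m=4\nu+O(\iota),\qquad r^2u_0=8\nu(1-\nu)+O(\iota),\qquad r^3u_0'=-32\nu^2(1-\nu)+O(\iota),\\
a\simeq\nu^2,\qquad r^2(\ln a)''=-4(1-\nu)(1+2\nu)+O(\iota).
\end{gathered}
\end{equation}
Moreover,
\begin{equation}\label{size}
|\nabla^ju_0|\lesssim(\lambda+r)^{-2-j},\qquad|\nabla v_0|\lesssim r(\lambda+r)^{-2},\qquad\frac{\vr}{\lambda+r}\lesssim1+\vr^{-\epsilon},
\end{equation}
and $u_0\gtrsim\vr^{-2+\epsilon}$ when $2\vr^2\le\theta_0$.
\end{lemma}

\begin{proof}
We have $m_t=m''+(m-1)m'/r$ and $0\le m\le4+\iota^2$. Rescaled parabolic estimates, up to the initial time, give $|r^j\partial_r^jm|\le C_j$. Parabolic estimates also upgrade the convergence to $U$ to $C^\infty_{loc}$. This proves the claims \eqref{close}, \eqref{size} for $r\le10\lambda/\iota$; at the origin, note that $a/r^4$ is smooth. Since $m$ is increasing, it also gives $|m-4|\le\iota^2$ for $r\ge5\lambda/\iota$. Interpolation then yields $|r^j\partial_r^jm|\lesssim\iota$ for $j\ge1$ and $r\ge10\lambda/\iota$, which covers the remaining $r$. The last bound in \eqref{size} holds because $\lambda\gtrsim\theta^{1/2+\epsilon}$.

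Finally, $u_0'\le0$ and $m\le5$ give $\partial_tu_0\ge u_0''+6u_0'/r$. Comparison with the heat flow in $\R^7$, started at time $t_1=-2\vr^2$, gives $u_0\gtrsim\vr^{-7}\lambda(t_1)^5\gtrsim\vr^{-2+\epsilon}$.
\end{proof}

\section{The inner theory}\label{innersec}
In this section $\|\cdot\|$ is the norm of $L^2(\R^2)$. Throughout the paper, $\|\cdot\|_2$ is the space-time $L^2$ norm and $\|\cdot\|_{\infty,2}$ is the supremum in time of the spatial $L^2$ norm. Set
\begin{gather*}
L[w,V]=\partial_tw-\Delta_yw+\nabla v_0\cdot\nabla_yw-2u_0w+\nabla u_0\cdot\nabla_yV,\\
\N w(y)=-\frac1{2\pi}\int\ln\frac{|y-\bar y|}{|\bar y|}\,w(\bar y)\,d\bar y,\qquad
\tn w_\alpha=\|r^\alpha w\|_{\infty,2}+\|\vr^{\alpha-1}(w,r\nabla w)\|_2 .
\end{gather*}
The Stein--Weiss inequality \cite{SW} for the kernel $|y-\bar y|^{-1}$, followed by Hardy's inequality, gives
\begin{equation}\label{SW}
\|r^{\alpha-1}\nabla\N w\|+\|r^{\alpha-2}\N w\|\lesssim\|r^\alpha w\|,\qquad0<\alpha<1 .
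\end{equation}

\begin{proposition}\label{inner}
There are $b\in(\frac34,1)$, $\iota$ and $\theta_0$ with the following property. Let $0<\beta<1$, $0<\theta_*\le\theta_0$ and $e_*=\exp((\theta/\theta_*)^\beta)$. Let $f$ be supported in $\{r\le1\}$, with $F=\|e_*\vr^{b+1}f\|_2<\infty$. Then there are smooth controls $c_0(t)\in\mathbb C$ and $c(t)\in\mathbb C^2$, supported in $\{\theta_*/2\le\theta\le\theta_*\}$, and a solution of
\[
L[w,\N w]+(c_0y+c)\cdot\nabla u_0=f\quad\text{in }\R^2\times(-\theta_0,0),\qquad w(\cdot,-\theta_0)=0,
\]
such that, uniformly in $\theta_*$,
\begin{equation}\label{innerest}
\tn{e_*w}_{b+\epsilon}\lesssim F,\qquad\theta_*|c_0|+\theta_*^{1/2}|c|\lesssim\theta_*^{(1-b)/2}F .
\end{equation}
The function $r^{b+\epsilon}w$ is continuous in time with values in $L^2$, and it vanishes as long as $f$, $c_0$ and $c$ do. Only angular modes of $f$ occur in $w$ and in $c_0r^2+c\cdot y$.
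\end{proposition}

\begin{proof}
\underline{Reductions:} By orthogonality we may treat one real angular mode at a time. Writing $f$ as a series, we may assume that it is a step function of $t$ with values in $C_c^\infty$. For given controls the forward solution is then unique, and it is smooth and rapidly decaying in $y$.

It suffices to prove \eqref{innerest} without $e_*$ on the left, and with
\[
F=\|(1+\theta/\theta_*)^2\vr^{b+1}f\|_2 .
\]
Indeed, let $\theta_j=j^{1/\beta}\theta_*$ for $j\ge1$. On $\{\theta\ge\theta_j\}$, $w$ coincides with the solution associated with $\theta_j$ and $f\one_{\theta\ge\theta_j}$. Multiply the square of its estimate by $e^{2j}$ and sum, using $\sum_{1\le j\le x}e^{2j}(x/j)^{4/\beta}\lesssim e^{2x}$.

\underline{Modes $\ell\ge2$:} With $V=\N w$, the radial profiles satisfy
\begin{equation}\label{mode}
w_t=w''+\frac{1+m}rw'+\Big(2u_0-\frac{\ell^2}{r^2}\Big)w-u_0'V'+f .
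\end{equation}
For $b\le\alpha<1$, integration by parts gives
\begin{equation}\label{energy}
\frac12\frac d{dt}\|r^\alpha w\|^2+\|(r^\alpha w)'\|^2=\int\Big[\alpha^2-\ell^2-\alpha m+\frac32r^2u_0\Big]r^{2\alpha-2}w^2+\int r^{2\alpha}w(f-u_0'V').
\end{equation}
The Mellin multiplier of $w\mapsto V'$ has modulus $|\zeta|/|\ell^2-\zeta^2|$ on the line $\operatorname{Re}\zeta=2-\alpha$. Hence
\[
\|r^{\alpha-2}V'\|\le\frac{2-\alpha}{3\alpha}\|r^{\alpha-1}w\| .
\]
For $\alpha=1$ and $\ell=2$, the bracket in \eqref{energy} is $-3+8\nu-12\nu^2\le-\frac53$, and $|r^3u_0'|\le\frac{128}{27}$, both up to $O(\iota)$. Since $\frac{128}{81}<\frac53$, we can fix $b$ close to $1$ so that, for small $\iota$ and uniformly in $\ell$,
\begin{equation}\label{high}
\|r^\alpha w\|_{\infty,2}+\|r^{\alpha-1}(w,r\nabla w)\|_2\lesssim\|r^{\alpha+1}f\|_2 .
\end{equation}

\underline{Mode $\ell=1$:} We factor out the translations; a similar device is used in \cite{LZ}. The source in \eqref{mode} is now $f-cu_0'$ with a scalar $c$. Let $A_w=\int_0^rws^2ds$ and $B=\int_r^\infty w\,ds$, so that $2V'=B-A_w/r^2$. Then
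\[
\partial_tA_w=A_w''+\frac{m-3}rA_w'+\frac{u_0}2A_w+\frac a2B+A_f+ca,
\]
as one checks by differentiating in $r$. The homogeneous solution $w=-u_0'$ has $A_w=a$ and $B=u_0$. Therefore $Z=A_w/a$ and $\tilde w=w+u_0'Z=aZ'/r^2$ satisfy
\begin{gather}
Z_t=Z''+\Big(\frac{m-3}r+\frac{2a'}a\Big)Z'+\int_r^\infty\frac ma\tilde w\,ds+\frac{A_f}a+c,\label{Z}\\
\tilde w_t=\tilde w''+\frac{1+m}r\tilde w'+\Big(2u_0-\frac1{r^2}+2(\ln a)''\Big)\tilde w+f+\frac{u_0'}aA_f .\notag
\end{gather}
The second equation is local and does not contain $c$. Its bracket in \eqref{energy}, for $\alpha=1$, is $-8+4\nu^2+O(\iota)$. Since $|u_0'|/a\lesssim r^{-3}$, Hardy's inequality controls its source. So $\tilde w$ satisfies \eqref{high}, for $b$ close to $1$. In particular $\|r^b\tilde w(t)\|\lesssim(1+\theta/\theta_*)^{-2}F$.

Let $\xi(t)$ be the average of $Z(\sqrt\theta\,\cdot,t)$ against a fixed bump function on $(1,2)$. By \eqref{Z} and one integration by parts,
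\[
|\dot\xi-c|\lesssim\int_{\sqrt\theta}^\infty|\tilde w|\,dr+\int_0^{2\sqrt\theta}|f|r^2dr\lesssim\theta^{-b/2}\|r^b\tilde w\|+\theta^{(1-b)/2}\|r^{b+1}f\| .
\]
Thus $\int_t^0|\dot\xi-c|\lesssim\min(\theta,\theta_*)^{1-b/2}F$. As $\dot\xi-c$ does not depend on $c$, we can choose $c$ as in the statement with $\xi(0)=0$. Then $|\xi|\lesssim\theta^{1-b/2}F$. Integrating $Z'=r^2\tilde w/a$ from $r\simeq\sqrt\theta$ gives
\[
|u_0'Z|+r|(u_0'Z)'|\lesssim|\tilde w|+\Big(\frac\vr{\lambda+r}\Big)^4\Big(\frac{\theta^{1-b/2}F}{\vr^3}+\frac1{r^3}\int_0^rs^2|\tilde w|\,ds+r\int_r^\infty\frac{|\tilde w|}{s^2}\,ds\Big).
\]
Now \eqref{size}, Hardy's inequalities, and \eqref{high} for $\tilde w$ with $\alpha=b$ and $\alpha=b+\epsilon$, give $\tn w_{b+\epsilon}\lesssim F$.

\underline{Mode $\ell=0$, choice of the control:} The double primitive $p=p_w=\int_0^rs\int_0^sw\,\bar s\,d\bar s\,ds$ vanishes at $r=0$ and solves
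\[
p_t=\Delta_yp+\frac{m-4}rp'+p_f+c_0\int_0^ra\,s\,ds,\qquad|p_f|\lesssim r^2\theta^{-b/2}\|\vr^{b+1}f\| .
\]
In the variables $z=y/\sqrt\theta$ and $\tau=\ln(\theta_*/\theta)$, with $\hat c=\theta^2c_0$, this reads
\[
p_\tau=\Delta p-\frac z2\cdot\nabla p+\frac{m-4}{|z|}p'+\theta p_f+\hat cP .
\]
Let $G$ be the radial part of $L^2(e^{-|z|^2/4}dz)$, and $G^1$ the corresponding $H^1$ space. By \eqref{close}, $\|P-4|z|^2\|_G\lesssim\iota$. The weight $\varpi=\theta^{-(3-b)/2}(1+\theta/\theta_*)^2$ satisfies $\|\varpi\theta p_f\|_{L^2_\tau G}\lesssim F$.

On $G$, the operator $\Delta-\frac z2\cdot\nabla$ has eigenvalues $0,-1,-2,\dots$, with first eigenfunctions $h_0=1$ and $h_1=|z|^2-4$. Points have zero capacity in the plane. So, given $\iota'>0$, there are $e_0,e_1$ vanishing near $0$ with $\|e_j-h_j\|_{G^1}\le\iota'$. Put $p_j=\langle p,e_j\rangle_G$. If $\iota$ and then $\theta_0$ are small in terms of $\iota'$, we get
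\begin{equation}\label{ode}
\partial_\tau p_j+jp_j=4\hat c\,\langle|z|^2,h_j\rangle_G+O\big(\|\theta p_f\|_G+\iota'\|p\|_{G^1}+\iota'|\hat c|\big),\qquad j=0,1 .
\end{equation}
Both numbers $\langle|z|^2,h_j\rangle_G$ are nonzero. Since $p(0)=0$, $m'\ge0$ and $m\le4+\iota^2$, integration by parts gives $\langle\frac{m-4}{|z|}p',p\rangle_G\le\iota\|p\|_G^2$. Also,
\[
\|\nabla p\|_G^2\ge(2-C\iota')\|p\|_G^2-C(p_0^2+p_1^2),\qquad\varpi_\tau\le\tfrac32\varpi .
\]
The energy estimate up to any time $\tau_1>1$ is therefore
\begin{equation}\label{pest}
\mathcal P:=\|\varpi p\|_{L^\infty_\tau G\cap L^2_\tau G^1}\lesssim F+\|\varpi(p_0,p_1,\hat c)\|_{L^2_\tau}.
\end{equation}

Take $\hat c=x_0\zeta_0+x_1\zeta_1$, where $\zeta_l\in C_c^\infty(0,\ln2)$ and $\int e^{j\tau}\zeta_l\,d\tau=\delta_{jl}$. Suppose that $p_0(\tau_1)=p_1(\tau_1)=0$. The weight $\varpi$ decays exponentially for $\tau<0$, and grows at the rate $(3-b)/2>1$ for $\tau>0$. Multiply \eqref{ode} by $e^{j\tau}$. Integration over the whole interval bounds $x_j$. Integration forward for $\tau<0$, and backward for $\tau>0$, bounds $p_j$. The result is
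\[
\|\varpi(p_0,p_1,\hat c)\|_{L^2_\tau}\lesssim F+\iota'\mathcal P .
\]
For small $\iota'$, \eqref{pest} gives $\mathcal P+\varpi(0)|(x_0,x_1)|\lesssim F$. The case $f=0$ shows that the linear map $(x_0,x_1)\mapsto(p_0,p_1)(\tau_1)$ is invertible, so the terminal condition can be met for every $f$. Letting $\tau_1\to\infty$ along a subsequence, we obtain $c_0$ as in \eqref{innerest} and $\|\varpi p\|_{L^2_\tau G}\lesssim F$.

\underline{Mode $\ell=0$, the bound on $w$:} With $\alpha=b+\epsilon$,
\[
\frac12\frac d{dt}\|\vr^\alpha w\|^2+\|\vr^\alpha w'\|^2\le\int\Big[\alpha(2-m)+\frac32\vr^2u_0\Big]\vr^{2\alpha-2}w^2+\int\vr^{2\alpha}w(f-c_0ru_0'-u_0'V').
\]
Hardy's inequality gives $\|\vr^{\alpha-2}V'\|\lesssim\|\vr^{\alpha-1}w\|$. For $r\ge\sqrt\theta$, the bracket is at most $-1$ and $\vr^3|u_0'|\lesssim\iota$. For $r\le\sqrt\theta$, both are $O(\theta^{-\epsilon'})$ for any $\epsilon'>0$. There we use the rescaled form of
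\[
\|w\|_{L^2(B_1)}\lesssim h\|w'\|_{L^2(B_1)}+h^{-C}\|p_w\|_{L^2(B_1)},\qquad0<h<1 .
\]
This follows from Poincar\'e's inequality on annuli of width $h$, because $\int w\zeta\,r\,dr=\int p_w(\zeta'/r)'dr$ for $\zeta\in C_c^\infty(0,1)$. Taking for $h$ a small multiple of a small power of $\theta$, we find
\[
\frac d{dt}\|\vr^\alpha w\|^2+\|\vr^{\alpha-1}(w,\vr w')\|^2\lesssim\theta^{b-4}\|p\|_G^2+\|\vr^{b+1}f\|^2+|c_0|\theta^{(b-1)/2}\|\vr^\alpha w\| .
\]
Since $\theta^{b-4}dt\le\varpi^2d\tau$, integration in time finishes the proof.
\end{proof}

From now on $b$, $\iota$ and $\theta_0$ are fixed, and
\[
\eta=\frac{1-b}4,\qquad\kappa=\frac\eta{10},\qquad\beta=\frac12-\kappa,\qquad\mu=\frac{\kappa\eta}{20},\qquad b'=b-\eta-\mu\in\Big(\frac12,1\Big).
\]

\section{The inner-outer gluing system}\label{gluing}
The components of a link have disjoint tubes, so we may assume that $\Gamma$ is connected. Parametrize it by arclength $s$, let $l_0$ be its length, and let $n_1,n_2$ be a parallel orthonormal normal frame over $s\in\R$. In the coordinates $x=\Gamma(s)+y_1n_1+y_2n_2$, the metric is $J^2ds^2+dy^2$, with $J=1-H(s)\cdot y$ and $H$ the curvature vector. With $D=-i\partial_s$,
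\[
\Delta=\Delta_y-DJ^{-2}D-J^{-1}H\cdot\nabla_y+J^{-3}(\partial_sJ)\partial_s .
\]
The pair $(u_0+w,v_0+V)$ solves \eqref{KS} if and only if
\begin{equation}\label{system}
\mathcal L(w,V)=-J^{-1}\big(H\cdot\nabla u_0,\ H\cdot\nabla v_0\big)+\big(w^2-\nabla w\cdot\nabla V,\ 0\big),
\end{equation}
where
\[
\mathcal L(w,V)=\big(L[w,V]-(\Delta-\Delta_y)w,\ -\Delta V-w\big).
\]

\subsection{The norms}
After one turn the frame has rotated by some angle $\vartheta_0$. Functions on the tube therefore expand in the modes $e^{iks+i\ell\vartheta}$ with $kl_0-\ell\vartheta_0\in2\pi\mathbb Z$. These modes are orthogonal for the measure $ds\,dy$, $0<s<l_0$, which we use throughout. We call $k$ the frequency. Functions of $D$ commute with $L$, $\Delta_y$ and $\N$.

Call $q$ a \emph{coefficient} if $q=\sum_jq_j(y)e^{ijs}$, summed over countably many real $j$, with $\sum_je^{4s_0|j|}\|q_j\|_{C^2}<\infty$. By analyticity we can fix $s_0>0$ so that $H$, $\partial_sH$ and $J^{-1}$ are coefficients in a thin tube. Define
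\[
W=e^{\phi|D|},\qquad\phi=2s_0+\theta^\beta-\psi(r),\qquad\psi(r)=2r+r^{1+\mu},\qquad Q_\delta=\{r<\delta,\ 0<\theta<\delta^2\}.
\]
We shall choose $\delta_0$ small, then $K_0$ large, then $\delta<\delta_0$ small. In particular $32\delta_0^2<\theta_0$, and $s_0<\phi<3s_0$ in $Q_{5\delta_0}$. Unless stated otherwise, constants do not depend on $K_0$, $\delta$ or the frequency.

For $K\in\{K_0,2K_0,4K_0,\dots\}$, the \emph{block} $f_K$ is the part of $f$ with $K/2<|k|\le K$, or with $|k|\le K_0$ if $K=K_0$. Sources are defined on $Q_\delta$, extended by zero, and measured by
\[
\|(f,g)\|_Y=\sum_KK\Big(\|\vr^{b+1-\eta}Wf_K\|_2+K^{3\mu}\|\vr^{b'}Wg_K\|_{\infty,2}\Big).
\]
If $z$ has frequencies $|k|\le4K$ and $q$ is a coefficient, the triangle inequality gives
\begin{equation}\label{coef}
\|\omega W(1+D^2/K^2)(qz)\|_{L^2}\lesssim\|\omega Wz\|_{L^2}
\end{equation}
at each time, for every weight $\omega(r,t)$. A function with such a bound contributes to the $Y$ norm as if it lay in block $K$. We use this without further comment.

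Let $\Lambda=K+1/\vr$ and $\omega_K=\vr^{b+\eta+1/2}\Lambda^{-1/2}$. For pairs with frequencies $|k|\le2K$ we put, with norms over $Q_{2\delta_0}$,
\[
\|(w,V)\|_{X_K}=\|\omega_KW(\Lambda^2w,\ \partial_tw-\Delta_yw)\|_2+\|\vr^{-1}\omega_KW(K\Lambda V,\ \Lambda\nabla_yV,\ \Delta_yV)\|_{\infty,2}.
\]
The space $X$ consists of the sums $\sum_Kx^K$ of such pairs, normed by $\inf\sum_KK\|x^K\|_{X_K}$. Functions measured in $\|\cdot\|_{\infty,2}$ are required to be continuous in $t\in(-\delta^2,0)$ with values in $L^2$.

For $R\ge0$ let $\vr_R=\sqrt{\vr^2+R^2}$ and $\Lambda_R=K+1/\vr_R$. A weight $\omega(r,t)>0$ is \emph{$R$-admissible} if $\vr_R|\nabla\omega|+\vr_R^2(|\nabla^2\omega|+|\omega_t|)\lesssim\omega$. Sums and products of powers of $\vr_R$ and $\Lambda_R$ are examples.

\begin{lemma}\label{reg}
Let $\omega$ be $R$-admissible, let $M\ge1$, and let $w,V$ have frequencies $|k|\le2K$. Take norms over $Q_{\delta'}$ on the left and over $Q_{2\delta'}$ on the right, where $\delta'\in\{\delta_0,2\delta_0\}$. Then
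\[
\|\omega W(M\Lambda_R\nabla_yw,\nabla_y^2w)\|_2+\|\omega W(M\Lambda_Rw,\nabla_yw)\|_{\infty,2}\lesssim\|\omega W(M^2\Lambda_R^2w,\ \partial_tw-\Delta_yw)\|_2 .
\]
At each time, $\|\omega W(\Lambda_R\nabla_yV,\nabla_y^2V)\|_{L^2}\lesssim\|\omega W(\Lambda_R^2V,\Delta_yV)\|_{L^2}$. Here $\Lambda_R^2V$ may be replaced by $\Lambda_R\nabla_yV$.
\end{lemma}

\begin{proof}
Fix $k$ and a time $t_1$. Apply the interior $L^2$ estimates on backward cylinders in $\{t\le t_1\}$ whose radius is a small multiple of $1/(M\Lambda_R)$, and sum. The weights $\omega$, $\Lambda_R$ and $e^{-|k|\psi}$ are comparable to constants on each cylinder. The remaining factor $e^{2|k|\theta^\beta}$ decreases in $t$, so it is a positive superposition of the functions $\one_{t\le t_1}$. Now sum over $k$. The elliptic case is the same, with discs.
\end{proof}

\begin{lemma}\label{product}
We have $\|(w\tilde w-\nabla w\cdot\nabla\tilde V,0)\|_Y\lesssim\|(w,V)\|_X\|(\tilde w,\tilde V)\|_X$. The $X$ norm also controls $\vr^{b+\eta-1/2}(\vr w,V,\nabla V)$ in $L_t^\infty L_y^4L_s^\infty(Q_{\delta_0})$.
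\end{lemma}

\begin{proof}
Let $z^\pm=e^{\pm\phi D}z=z(s\mp i\phi,y,t)$. These operations are multiplicative, and the $L^2$ norm of $\omega Wz$ is comparable to that of $\omega(z^+,z^-)$. By Lemma \ref{reg} and Sobolev's inequality on discs of radius $\simeq1/\Lambda$, the $X_K$ norm controls
\[
\vr^{b+\eta+1/2}(\Lambda w,\nabla w)^\pm\text{ in }L^2_tL^4_yL^2_s,\qquad\vr^{b+\eta-1/2}(\vr w,KV,\nabla V)^\pm\text{ in }L^\infty_tL^4_yL^2_s .
\]
Applying this also to $\partial_s(w,V)$, we may replace $L^2_s$ by $L^\infty_s$ at the cost of a factor $K$. Now take unit elements of $X_K$ and $X_{K'}$ with $K'\le K$. Up to the coefficient $J^{-2}$, their product $z$ has frequencies $|k|\le4K$, and $\|\vr^{2b+2\eta}Wz\|_2\lesssim K'$. Since $2b+2\eta<b+1-\eta$, its $Y$ norm is $O(KK')$.
\end{proof}

\begin{proposition}\label{linear}
For each $(f,g)\in Y$ there is a solution of $\mathcal L(w,V)=(f,g)$ in $Q_\delta$ with $\|(w,V)\|_X\le C(K_0)\|(f,g)\|_Y$.
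\end{proposition}

Put $R_1=K^{-1-\kappa}$. Every source is a sum of single-block sources of four kinds, whose norms add up to at most $2\|(f,g)\|_Y$:
\begin{itemize}
\item[(a)] $K=K_0$;
\item[(b)] $K>K_0$, $g=0$, and $f$ is supported in the inner region $\vr\le R_1$;
\item[(c)] $K>K_0$, $g=0$, and $f$ is supported in the outer region $\vr\ge R_1$;
\item[(d)] $K>K_0$ and $f=0$.
\end{itemize}
For each kind we construct a pair with the required $X$ bound, whose \emph{error} $\mathcal L(w,V)-(f,g)$ has $Y$ norm at most $\frac14\|(f,g)\|_Y$. Proposition \ref{linear} then follows by iteration. Below we omit the factor $K$ common to both norms. We shall use two consequences of \eqref{size} and \eqref{SW}, on $Q_{4\delta_0}$ and on $Q_\delta$ respectively:
\begin{gather}
\|\vr^{b+\eta+1}(L[w,\N w]-\partial_tw+\Delta_yw)\|_2\lesssim\tn w_{b+\epsilon},\label{lower}\\
\|\vr^{b+1-\eta}W(\nabla u_0\cdot\nabla_yV)\|_2\lesssim\delta^{\mu/2}\|\vr^{b'-1}W\nabla_yV\|_{\infty,2}.\label{feedback}
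\end{gather}

\subsection{Low frequencies}
In case (a) constants may depend on $K_0$, so $W$ plays no role. Apply Proposition \ref{inner} to each frequency of $f$, with $\theta_*=\theta_0$. The controls then vanish in $Q_{4\delta_0}$, and $F\lesssim\delta^\eta\|(f,0)\|_Y$. By \eqref{lower} and Lemma \ref{reg}, $\|(w,\N w)\|_{X_K}\lesssim F$. The error $-(\Delta-\Delta_y)(w,\N w)$ contains at most one $y$-derivative, so it is also $O(F)$.

For $g$ we take the pair $(0,\N g)$. By \eqref{SW} it is bounded in $X_K$. By \eqref{SW} and \eqref{feedback}, its error is $O(\delta^{\mu/2})\|(0,g)\|_Y$.

\subsection{Sources in the inner region}
In case (b) we work at one frequency $k$ and omit the factor $e^{iks}$. The estimates are then summed by orthogonality. Take $\theta_*=|k|^{-1/\beta}$, so that
\[
K^{-2-5\kappa}\le\theta_*\le R_1^2,\qquad W=e^{2s_0|k|}\,e_*\,e^{-|k|\psi}.
\]
Drop the constant $e^{2s_0|k|}$ and normalize $\|e_*\vr^{b+1-\eta}f\|_2=1$. Proposition \ref{inner} gives $\hat w$, $\hat V=\N\hat w$, $c_0$ and $c$, all vanishing for $\theta\ge R_1^2$, with
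\[
F\le R_1^\eta=K^{-\eta-\kappa\eta},\qquad\theta_*|c_0|+\theta_*^{1/2}|c|\lesssim A:=K^{b-1}F .
\]
We realize the controls by a solution of $\Delta_yh=k^2h$, written with modified Bessel functions:
\[
h=\frac{2c_0}{k^2}I_0(kr)+(c\cdot y)\frac{2I_1(kr)}{kr}.
\]
With $\chi=\chi_0(Kr)$, set
\[
E=\nabla u_0\cdot\big(\nabla h-\chi(c_0y+c)\big),\qquad w_1=-\int_{-\theta_0}^tE\,dt,\qquad(w,V)=(\chi\hat w+w_1,\ \chi\hat V+h).
\]
On the support of the controls, $|c_0|\vr+|c|\lesssim A\vr/\theta_*$. The Taylor expansion of $h$ shows that the second factor of $E$ is smaller than this by $(K\vr)^2$ when $Kr\le1$. With \eqref{size} we obtain, for $j\le2$,
\begin{equation}\label{point}
\theta_*|\nabla^jE|+|\nabla^jw_1|\lesssim AK^{2+\epsilon}\Lambda^je^{|k|r},\qquad|\nabla^jh|\lesssim AK^{5\kappa+j}e^{|k|r}.
\end{equation}
These functions vanish for $\theta\ge\theta_*$, and $W\lesssim e^{-2|k|r}$ for $\theta\le\theta_*$. All their weighted norms are therefore estimated by scaling at $r\simeq1/K$.

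\underline{The $X_K$ norm:} The terms $E$ and $\chi(c_0y+c)\cdot\nabla u_0$ contribute $O(A\theta_*^{-1/2}K^{-b-\eta+\epsilon})$, and $h$ contributes $O(K^{5\kappa-\eta}F)$. Both are $O(F)$. So are the other terms, by \eqref{point}, \eqref{innerest}, \eqref{SW}, \eqref{lower} and Lemma \ref{reg}.

\underline{The error:} First replace $\Delta$ by $\Delta_y-k^2$. The control terms cancel against $\nabla u_0\cdot\nabla h+\partial_tw_1$. What remains in the two equations is bounded, respectively, by
\begin{gather*}
\big(K^2|\hat w|+K^2r|\nabla\hat w|+K^4|\hat V|\big)\one_{\vr\le3/K}+AK^{2+\epsilon}\vr^{-\epsilon}\Lambda^2e^{|k|r}\one_{\theta\le\theta_*},\\
\big(K^2|\hat V|+K|\nabla\hat V|\big)\one_{\vr\le3/K}+|w_1| .
\end{gather*}
By \eqref{innerest} and \eqref{SW}, the $Y$ norm of these terms is $O(K^{\eta+4\mu+\epsilon}F)=O(K^{-\kappa\eta/2})$. The operator $\Delta-\Delta_y-\partial_s^2$ is a combination of $y\partial_s^2$, $\partial_s$ and $\nabla_y$ with coefficients. At $\vr\lesssim1/K$ it is one order smaller, and its contribution is $O(K^{-1+2\eta+4\mu}F)$. For $K_0$ large this settles case (b).

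\section{The outer theory}\label{outersec}
We treat the Laplace operator ($j=0$) and the heat operator ($j=1$) together. Let
\[
P_j=j\partial_t-\Delta_y+DJ^{-2}D,\qquad\mathsf g_j^2=K^3(r+1/K)^{\mu-1}+jK\theta^{\beta-2},\qquad R_0=K^{-1+2\mu}.
\]
For $j=1$ we work in $Q_{4\delta_0}$, and for $j=0$ on one of its time slices. In both cases $\|\cdot\|$ is the $L^2$ norm. With $R=R_j$ we have
\begin{equation}\label{gain}
\mathsf g_0\gtrsim K^{\mu/2}\vr_R^{-1}\Lambda_R,\qquad\mathsf g_1\gtrsim\mathsf g_*:=K^{\kappa/5}\vr_R^{-1}\Lambda_R+\vr_R^{(\mu-1)/2}\Lambda_R^{3/2}.
\end{equation}
The first bound follows from $KR_0^{1+\mu}\ge K^\mu$. For the second, put $x=K\vr_R\ge K^{-\kappa}$. Then
\[
K^{-4}\mathsf g_1^2\gtrsim K^{-\mu}(1+x)^{\mu-1}+K^{2\kappa}x^{-3-2\kappa}.
\]
To dominate the first term of $\mathsf g_*$, use the second summand for $x\le K^{\kappa/2}$ and the first for larger $x$. The second term of $\mathsf g_*$ matters only for $x\ge1$, where the first summand dominates it.

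\begin{theorem}\label{outer}
Let $\omega$ be $R_j$-admissible and let $f$ lie in a block $K>K_0$. If $\delta_0$ is small and $K_0$ is large, there is $w$ with frequencies $|k|\le2K$ such that $P_jw=f+e$ and
\[
\|\omega Ww\|+K^{-1}\|\omega W(1+D^2/K^2)e\|\lesssim\|\mathsf g_j^{-1}\omega Wf\| .
\]
\end{theorem}

\begin{proof}
By complex conjugation we may assume that the frequencies of $f$ are positive.

\underline{First Step:} Let $\bar r=\sqrt{r^2+M^2K^{-2}}$, with a large constant $M$. Put $\Psi=\psi(\bar r)$ and $\bar\phi=2s_0+\theta^\beta-\Psi$. Since $|\bar\phi-\phi|\lesssim M/K$, the operators $e^{\bar\phi D}$ and $W$ are comparable on frequencies in $I=[K/8,8K]$. The adjoint of $\tilde P=e^{\bar\phi D}P_je^{-\bar\phi D}$ is $\mathcal S+\mathcal A$, where
\begin{align*}
\mathcal S&=-\Delta_y-|\nabla\Psi|^2D^2+Dq_1D+j\beta\theta^{\beta-1}D,\\
\mathcal A&=-j\partial_t+(2\nabla\Psi\cdot\nabla_y+\Delta_y\Psi)D-iDq_2D,
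\end{align*}
and $q=q_1+iq_2=J^{-2}(s-i\bar\phi,y)$. Here $\mathcal S$ is symmetric and $\mathcal A$ is antisymmetric.

Let $z$ be smooth and compactly supported, with frequencies in $I$. Then $\|\tilde P^*z\|^2\ge\|\mathcal Sz\|^2+\langle[\mathcal S,\mathcal A]z,z\rangle$, and
\begin{align*}
\langle[\mathcal S,\mathcal A]z,z\rangle={}&4\langle\nabla^2\Psi\,\nabla_yDz,\nabla_yz\rangle+4\langle\nabla^2\Psi(\nabla\Psi,\nabla\Psi)D^3z,z\rangle\\
&-\langle(\Delta_y^2\Psi)Dz,z\rangle+j\beta(1-\beta)\langle\theta^{\beta-2}Dz,z\rangle+\mathcal R .
\end{align*}
The remainder $\mathcal R$ collects the terms with derivatives of $q$. The $s$-derivatives of $q$ are $O(r)$, which compensates for $\Delta_y\Psi=O(1/\bar r)$. Also $\nabla_yq$ and $\Delta_yq$ are bounded, and $q_t=O(\theta^{\beta-1})$. Hence
\[
|\mathcal R|\lesssim K^3\|z\|^2+K\|\nabla_yz\|^2+jK\|\theta^{\beta-1}z\|^2 .
\]
Next,
\[
\nabla^2\Psi\ge\mathsf h:=2M^2K^{-2}\bar r^{-3}+\mu\bar r^{\mu-1},\qquad|\nabla\Psi|\ge r/\bar r,\qquad K|\Delta_y^2\Psi|\lesssim M^{-2}K^3\mathsf h .
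\]
Outside the disc $r\le\sqrt M/K$ we have $|\nabla\Psi|^2\gtrsim1/M$. On the disc of twice that radius, $\mathsf h$ is comparable to a constant and we use Poincar\'e's inequality. It follows that the first two terms of the commutator control $K\int\mathsf h|\nabla_yz|^2+M^{-1}K^3\int\mathsf h|z|^2$. Fix $M$ so large that they absorb the third term. For small $\delta_0$ and large $K_0$, both $\mathsf h$ and $\theta^{-\beta}$ are large, so $\mathcal R$ is absorbed too. Thus
\begin{equation}\label{carleman}
\|\mathcal Sz\|+\|\mathsf g_jz\|\lesssim\|\tilde P^*z\| .
\end{equation}

\underline{Second Step:} Pair $\mathcal Sz$ with $\vr_R^{-2}z$. The last term of $\mathcal S$ is nonnegative, so by \eqref{gain} and \eqref{carleman},
\[
\|\vr_R^{-1}(\nabla_yz,\Lambda_Rz)\|^2\lesssim\|\mathcal Sz\|\,\|\vr_R^{-2}z\|+\|\vr_R^{-1}\Lambda_Rz\|^2\lesssim K^{-\mu/2}\|\tilde P^*z\|^2 .
\]
The left side controls $\|\omega^{-1}\tilde P^*(\omega z)-\tilde P^*z\|^2$. For large $K_0$ we conclude that
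\[
\|\mathsf g_j\omega^{-1}z\|\lesssim\|\omega^{-1}\tilde P^*z\| .
\]

\underline{Third Step:} Let $\tilde f=e^{\bar\phi D}f$. The Hahn--Banach theorem gives $\tilde w$ with $\|\omega\tilde w\|\lesssim\|\mathsf g_j^{-1}\omega\tilde f\|$ and $\langle\tilde w,\tilde P^*z\rangle=\langle\tilde f,z\rangle$ for all $z$ as above. Let $\Pi$ be a fixed smooth function of $D/K$, supported in $[\frac14,2]$ and equal to $1$ on $[\frac12,1]$. Then $\Pi\tilde P\tilde w=\tilde f$. Put $w=e^{-\bar\phi D}\Pi\tilde w$.

On frequencies in $I$, the function $e=P_jw-f$ agrees with $e^{-\bar\phi D}D[q,\Pi]D\tilde w$. The operator $D[q,\Pi]D$ has norm $O(K)$, because the symbol of $\Pi$ has Lipschitz constant $O(1/K)$ and the Fourier coefficients of $q$ decay exponentially. Outside $I$, $e$ agrees with $DJ^{-2}Dw$. This involves only frequencies of $J^{-2}$ of size at least $K/8$, so it is exponentially small in the stated norm.
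\end{proof}

\begin{proof}[End of the proof of Proposition \ref{linear}]
\underline{Case (c):} Let $R=R_1$ and normalize $\|\vr^{b+1-\eta}Wf\|_2=1$. Theorem \ref{outer}, with $j=1$ and $\omega=\vr_R^{b+1-\eta}\mathsf g_*$, gives $\hat w$ with
\[
K^{\kappa/5}\|\vr_R^{b-\eta}\Lambda_RW\hat w\|_2+\|\vr_R^{b-\eta+(1+\mu)/2}\Lambda_R^{3/2}W\hat w\|_2\lesssim1 .
\]
The function $e/K$ obeys the same bound. Since $\partial_t\hat w-\Delta_y\hat w=f+e-DJ^{-2}D\hat w$, Lemma \ref{reg} with $\omega=\vr_R^{b-\eta}\Lambda_R^{-1}$ and $M=K^{\kappa/10}$ gives
\[
\|\vr_R^{b-\eta}W\nabla_y\hat w\|_2+\|\vr_R^{b-\eta}W\hat w\|_{\infty,2}\lesssim K^{-\kappa/10}.
\]
Take $w=(1-\chi_0(2\vr/R))\hat w$ and $V=0$. On the support of $w$ we have $\vr\simeq\vr_R\ge K^{-2}$, so these estimates bound the $X_K$ norm. The error in the first equation consists of $e$, cut off, and of terms of size $K^\epsilon\vr^{-1}(\Lambda\hat w,\nabla_y\hat w)$. The error in the second equation is $-w$. Their $Y$ norm is $O(K^{5\mu-\kappa/10})$, which is small.

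\underline{Case (d):} Fix $t$ and normalize $\|\vr^{b'}Wg\|=1$, which corresponds to a $Y$ norm $K^{3\mu}$. Put
\[
V_1=\chi_0(Kr)\,\N[g\one_{\vr\le1/K}],\qquad g_1=g+(\Delta_y+\partial_s^2)V_1 .
\]
By \eqref{SW}, $\|\vr_{1/K}^{b'}Wg_1\|\lesssim1$. Apply Theorem \ref{outer} to $g_1$, with $j=0$ and $\omega=K^{3/2}\vr_{R_0}^{b'+(\mu-1)/2}$, and then Lemma \ref{reg}. Since $\vr_{1/K}\le\vr_{R_0}\le K^{2\mu}\vr_{1/K}$, the solution $V_2$ satisfies
\[
K^{1/2}\|\vr_{1/K}^{b'-1/2}W(KV_2,\ \nabla_yV_2,\ K^{-1}\nabla_y^2V_2,\ e)\|\lesssim K^{3\mu}.
\]
On the disc $r\le1/K$, Sobolev's inequality gives $\|r^{b'-1}z\|\lesssim K^{1-b'}\|(z,K^{-1}\nabla_yz)\|$. Hence $V=V_1+V_2$ satisfies
\[
\|\vr^{b'-1/2}\Lambda^{1/2}W(KV,\ \nabla_yV,\ \Lambda^{-1}\Delta_yV)\|\lesssim K^{3\mu}.
\]
This bounds the $X_K$ norm of $(0,V)$. The error in the second equation consists of $e$ and of coefficients times $(KV_l,\nabla_yV_l)$, $l=1,2$. Its relative size is $O(K^{3\mu-1/2})$. By \eqref{feedback}, the error in the first equation has relative size $O(\delta^{\mu/2})$.

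To make $V$ continuous in time, perform this construction at a sufficiently fine, locally finite set of times in $(-\delta^2,0)$, and patch with a partition of unity in $t$. The norms at nearby times are comparable and $g$ is continuous, so the additional error is as small as we wish.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proofsec}
By \eqref{size} and \eqref{coef}, the first term on the right of \eqref{system} has $Y$ norm at most $C(K_0)\delta^{1/2}$. Let $\mathcal Q$ be the quadratic term. Put $x_0=0$, and let $x_1$ be the solution given by Proposition \ref{linear} for the first term. Use that proposition again to solve successively
\[
\mathcal L(x_{l+1}-x_l)=\mathcal Q(x_l)-\mathcal Q(x_{l-1}),
\]
taking real parts at each step. By Lemma \ref{product}, for small $\delta$ the sequence converges geometrically in $X$. Its limit $(w,V)$ solves \eqref{system} in $Q_\delta$.

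It remains to obtain pointwise bounds. In Euclidean variables,
\[
w_t-\Delta w+\nabla\cdot(w\nabla V)=-\nabla\cdot(w\nabla v_0+u_0\nabla V)+O(\vr^{-3-\epsilon}).
\]
Around a point of $Q_{\delta/2}$, rescale the backward cylinder of radius $\vr/4$ to unit size. By Lemma \ref{product}, the rescaled functions $\vr^2w$, $V$ and $\vr\nabla V$ are $O(\vr^{3\eta})$ in $L^\infty_tL^4_x$. So the drift on the left is bounded in that space, and the flux on the right is $O(\vr^{3\eta-\epsilon})$ there. Since $4>3$, the local boundedness and H\"older estimates for divergence form equations \cite[Chapter III]{LSU} apply. With Lemma \ref{planar} they give
\[
|w|\lesssim\vr^{-2+2\eta}\lesssim\vr^\eta u_0 .
\]
This proves (ii) and (iii), and $u=u_0+w>0$ on $Q_{\delta'}$ for all small $\delta'$.

Elliptic and parabolic Schauder estimates, used alternately, now bound all space derivatives of $u$ and $v$ where $\vr$ is bounded below. This is (i). Since $V$ is continuous in time, these derivatives and $u_t$ are continuous, so the solution is classical.\qed

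\subsection{The multi-ring framework in $\R^n$}
\begin{proof}[Proof of Theorem \ref{rings}]
All functions depend only on $(|x'|,x_n,t)$. Near each ring we use $y=(|x'|-r_j,x_n-z_j)$, so that $r=d$ and $\Delta=\Delta_y+\frac{n-2}{|x'|}\partial_{y_1}$. Fix a small $\delta_0$ and put
\[
\vr=\sqrt{d^2+\theta},\qquad\chi=\chi_0(d/\delta_0),\qquad u_1=\chi u_0+\chi_0(d/2\delta_0).
\]
Let $\N_n$ be the Newtonian potential in $\R^n$, and let $\mathcal L_1$ be the linearization of the Cauchy problem at $u_1$. On $\R^n\times[-T,0)$ define
\begin{gather*}
|f|_\alpha=\sup\vr^\alpha(1+|x|)^{n+1-\alpha}|f|,\\
\|w\|_*=|w|_{1+b+\eta}+|\nabla w|_{2+b+\eta}+\sup\min(1,\vr)^{b+\eta}|\nabla\N_nw| .
\end{gather*}

Suppose that $-\Delta_yV=w$. Then $\N_n[\chi w]-\chi V$ is the potential of a function supported in $d\le2\delta_0$, of size $|\nabla V|+|V|\one_{d\ge\delta_0}$. Its gradient is bounded if this size is $O(d^{-\alpha})$ with $\alpha<1$. It is $O(\vr^{-\epsilon})$ near $\Gamma$ if the size is $O((\lambda+d)^{-1})$. The second case applies to $v_0$, so the error of $u_1$ is bounded in $|\cdot|_{3+\epsilon}$.

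Let $|f|_{3+b-\eta}=1$, and take $\delta\ll\delta_0$ and $T\le\delta^2$. At each ring apply Proposition \ref{inner} to $f\one_{d\le\delta}$, extended by zero, with $\theta_*=\theta_0$. Here $F\lesssim\delta^\eta$, and the controls vanish for $\theta<\theta_0/2$. By \eqref{lower}, Lemma \ref{reg} and elliptic estimates we bound $V=\N w$ and $\nabla V$ pointwise. Parabolic estimates on cylinders of radius $\vr^{1+\epsilon}$ then bound $w$ and $\nabla w$. For $\vr\le3\delta_0$ the result is
\[
|w|+\vr|\nabla w|+\vr^{-1}|\nabla V|+\vr^{-2}|V|\lesssim\delta^\eta\vr^{-1-b-\eta}.
\]
Since $b+\eta<1$, the previous paragraph gives $\|\chi w\|_*+|\mathcal L_1(\chi w)-f\one_{d\le\delta}|_{3+\epsilon}\lesssim\delta^\eta$.

For $f\one_{d>\delta}$, solve the free heat equation with zero datum at $t=-T$. The solution in $\|\cdot\|_*$, and its error in $|\cdot|_{3+\epsilon}$, are at most $C(\delta)\sqrt T$.

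Choose $\delta$ and then $T$ small, and iterate. We solve $\mathcal L_1w=f$ with $\|w\|_*$ as small as we wish, and with $w(\cdot,-T)$ supported in $d\le2\delta_0$. Moreover $|\nabla\cdot(w\nabla\N_n\tilde w)|_{3+b-\eta}\lesssim\|w\|_*\|\tilde w\|_*$. The iteration used for Theorem \ref{main} therefore gives a solution $u=u_1+w$ with $\|w\|_*$ small.

For $d\le2\delta_0$ we have $|w|\lesssim\|w\|_*\vr^\eta u_1$. So $u(\cdot,-T)$ is nonnegative and compactly supported. At later times $u$ is positive and decays exponentially. After replacing $T$ by $T/2$, properties (i)--(iii) follow as before.
\end{proof}

\section{Proof of Theorem \ref{generic}}\label{gensec}
We show that there are too few solutions, by counting in the manner of \cite{KT,Ma}.

Let $u$ satisfy \eqref{class}, and fix a rational $t_0\in(-T,0)$. After changing $a$ and $C$,
\begin{equation}\label{compact}
\|e^{a|x|}u(t_0)\|_{L^1}+\|e^{a|\xi|}\hat u(t_0)\|_{L^\infty}\le C .
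\end{equation}
The first bound propagates because the drift is bounded up to time $t_0$. The second is analytic smoothing as in \cite{FT}: from a time $t_1$ slightly before $t_0$, Duhamel's formula is a contraction for the norm $\sup_t\|e^{\sqrt{t-t_1}|\xi|}\hat u\|_{L^1\cap L^\infty}$. So all the solutions fall into countably many classes, on each of which $t_0,a,p,C$ are fixed. Fix one class $\mathcal C$. Write $N=e^{2|\ln\theta|^p}$, and take $\theta$ small in terms of $\mathcal C$.

\underline{First Step: finitely many models.} We have $\|\nabla v\|_\infty\lesssim\|u\|_{L^1}^{1/3}\|u\|_\infty^{2/3}\le\theta^{-0.7}$. Parabolic estimates then bound $\nabla u$ by a power of $1/\theta$. The logarithmic estimate for singular integrals gives $\|\nabla^2v\|_\infty\le N/\theta$. The maximum principle for $(t-t_1)|\nabla u|^2+u^2$, on a time interval of length $\simeq\theta/N$, improves the gradient bound to
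\begin{equation}\label{grad}
\|\nabla u\|_\infty\lesssim(N/\theta)^{3/2}.
\end{equation}
For two solutions in $\mathcal C$, the difference $V=v-\tilde v$ satisfies
\[
\frac12\frac d{dt}\int|\nabla V|^2\le\int\Big(u+\frac{\tilde u}2\Big)|\nabla V|^2+\int\nabla^2\tilde v(\nabla V,\nabla V)\lesssim\frac N\theta\int|\nabla V|^2 .
\]
Thus $\|\nabla V\|_{L^2}$ grows by at most $e^{N^2}$ between $t_0$ and $t$. If $\|\nabla V(t_0)\|_{L^2}\le e^{-2N^2}$, interpolation with \eqref{grad} gives $\|u(t)-\tilde u(t)\|_\infty\le1$.

By \eqref{compact}, $\hat u(t_0)$ is bounded and holomorphic in a fixed strip, and it decays exponentially. To the required accuracy it is described by Taylor polynomials of degree $O(N^2)$ on $O(N^6)$ small cubes, with $O(N^2)$ digits per coefficient. Hence there are at most $\exp(N^{15})$ solutions $u^i\in\mathcal C$ such that each $u\in\mathcal C$ has $\|u(t)-u^i(t)\|_\infty\le1$ for some $i$.

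\underline{Second Step: locating the blow-up set.} We claim that $x_0$ is not a blow-up point if $u(t)\le1/(2\theta)$ on $B(x_0,\theta^{1/4})$.

Let $\theta_l=2^{-l}\theta$, $\rho_0=\theta^{1/4}$, $\rho_{l+1}=\rho_l-\theta_l^{0.28}$ and $M_0=1/(2\theta)$. Suppose that $u(-\theta_l)\le M_l$ on $B(x_0,\rho_l)$. Solve $\dot Z=Z^2$ with $Z(-\theta_l)=M_l$. For times $\bar t\in[-\theta_l,-\theta_{l+1}]$, the function $u-Z$ solves a linear equation with drift $O(\theta_l^{-0.7})$ and potential $u+Z$. As long as $Z\le2/\theta$, it lies below the supersolution
\[
\theta_l^{-2}\exp\Big(\theta_l^{-1/2}\big(\sqrt{|x-x_0|^2+\theta_l}-\rho_l\big)+C\theta_l^{-1.2}(\bar t+\theta_l)\Big).
\]
On $B(x_0,\rho_{l+1})$ this is at most $\theta_l$. So we may take $M_{l+1}=Z(-\theta_{l+1})+\theta_l$, and then $1/M_{l+1}\ge1/M_l-\frac34\theta_l$. By induction $M_l\le2/\theta$ and $\rho_l\ge\rho_0/2$ for all $l$. This proves the claim.

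The blow-up set of each $u\in\mathcal C$ therefore lies in one of the closed sets
\[
E_i=\Big\{x:\max_{\overline B(x,\theta^{1/4})}u^i(t)\ge\frac1{4\theta}\Big\}.
\]
By \eqref{grad}, each point where $u^i(t)\ge1/(4\theta)$ is the centre of a ball of radius $\theta^{1/2}$ carrying mass at least $\theta^{1/2+\epsilon}$. The total mass is bounded, so a covering argument gives $|E_i|\le\theta^{1/5}$.

\underline{Third Step: perturbing the curve.} Fix an arc $I\subset S^1$ and an embedding. Choose $\lceil N^{16}\rceil$ equally spaced points inside $I$. Move their images by independent random vectors, uniform in $B(0,\theta^{1/20})$, using rescaled bump functions with disjoint supports. Since $N=\theta^{-o(1)}$, this perturbation tends to zero in $C^\infty$ as $\theta\to0$.

Each moved point lies in a given $E_i$ with probability $O(\theta^{1/20})\le1/e$. So the probability that some $E_i$ contains all of them is at most $\exp(N^{15}-N^{16})<1$.

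Let $\mathcal B_\theta$ be the closed set of embeddings that map $I$ into some $E_i$. We have shown that $\bigcap_\theta\mathcal B_\theta$ has empty interior. It contains every embedding that maps $I$ into the blow-up set of a member of $\mathcal C$. Taking the union over all classes and over a countable basis of arcs, we obtain a meagre set. Its complement is the required residual set.\qed

\end{document}
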